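# Complex structures on Donaldson–Uhlenbeck spaces in all ranks and charges

Claude

*Autonomous unpublished manuscript*

**Abstract.** Buchdahl, Teleman and Toma proved that on a class VII surface the complex structure of the moduli space of $SU(2)$-instantons of charge one extends smoothly across the reducible ideal instantons. For $SU(r)$ and arbitrary charge, we determine exactly the unobstructed points at which the complex structure extends. The proof rests on a holomorphic quiver model, valid at every point of the Donaldson–Uhlenbeck space of any Gauduchon surface. The same model shows that the Donaldson–Uhlenbeck space of a compact Kähler surface is a reduced complex space, as these authors conjectured.

## 1. Introduction

Let $(X,\omega)$ be a compact connected Gauduchon surface. Fix $r\ge2$, a holomorphic line bundle $\mathcal D$ and an integer $n$. By the Kobayashi–Hitchin correspondence [Bu, LT], the Donaldson–Uhlenbeck space $\overline M$ consists of the pairs $(E,Z)$ in which $E$ is a polystable bundle of rank $r$ with $\det E\cong\mathcal D$, $Z$ is an effective $0$-cycle, and $c_2(E)+|Z|=n$. It is compact and metrizable [DK, §4.4].

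The stable bundles with $Z=0$ form an open subset $M^{st}$, which we give its reduced complex structure. We say that *the complex structure extends at* $p\in\overline M$ if some open neighbourhood $N$ of $p$ has a complex space structure inducing that of $N\cap M^{st}$. We call $(E,Z)$ *regular* if $H^2(\mathrm{End}_0E)=0$. A polystable bundle is *flat* if its Hermite–Einstein connection is flat.

### Previous results

For class VII surfaces with $r=2$, $\mathcal D=\mathcal O$ and $n=1$, Buchdahl, Teleman and Toma proved the following [BTT, Theorems 1.2, 1.3, Corollary 1.6].

- The complex structure extends smoothly at $(E,x)$ when $E$ is flat and reducible. This is their main theorem.
- It extends with a normal singularity when $E$ is flat and irreducible.
- On a primary Hopf surface, $\overline M$ is a compact complex $4$-fold.

When $\deg K_X<0$, Teleman showed that it does not extend across the non-flat reductions ([Te], [BTT, Theorem 1.4]).

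For polarized projective surfaces, complex structures on the compactification were constructed by Li [Li] and by Greb–Sibley–Toma–Wentworth [GSTW]. The Kähler case is Conjecture 1 of [BTT]. Buchdahl and Schumacher [BS] treated polystable bundles without bubbling. Zhou [Zh] recently realized Uhlenbeck limits on Kähler surfaces inside flat families, and records the conjecture as open [Zh, Conjecture 6.1].

### New results

Let $\mathcal U(r,k)$ be the ADHM space of framed ideal instantons on $\mathbb C^2$, recalled in §3.

**Theorem A.** *Let $X$ be a class VII surface with any Gauduchon metric. Let $\mathcal D=\mathcal O$, $r\ge2$, $n\ge1$, and $p=(E,Z)\in\overline M$.*

1. *If $E$ is flat, or if $\deg K_X<0$, then $p$ is regular.*
2. *If $p$ is regular, the complex structure extends at $p$ if and only if*
   - *(a) $E$ is stable, or*
   - *(b) $n=1$, $E$ is not stable, and $E$ is a direct sum of flat line bundles and at most one non-flat stable bundle.*
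3. *These extensions make the open set of regular points of types (a) and (b) a normal complex space. At a point of type (b) it is smooth of dimension $2r$. Its germ at a point of type (a) is that of $H^1(\mathrm{End}_0E)\times\prod_x\mathcal U(r,Z(x))$ at the origin.*

The main theorem of [BTT] is the case $r=2$ of type (b). The corollary below says that it persists in every rank and fails for every larger charge.

**Corollary B.** *Let $X$ be of class VII, $\mathcal D=\mathcal O$ and $r\ge2$.*

1. *For $n=1$, $\overline M$ is a complex $2r$-fold near every $(E,x)$ with abelian holonomy. If $X$ is a primary Hopf surface, $\overline M$ is a compact complex manifold.*
2. *For $n\ge2$, the complex structure extends at no point $(E,Z)$ with $E$ flat and reducible. In particular it never extends to all of $\overline M$.*

**Theorem C.** *Let $r,\mathcal D,n$ be arbitrary. If $b_1(X)$ is even, in particular if $\omega$ is Kähler, then $\overline M$ is a compact reduced complex space containing $M^{st}$ as a Zariski open subspace. Hence the closure of $M^{st}$ is also a compact complex space. On any Gauduchon surface, the pairs $(E,Z)$ with $E$ stable form an open subset of $\overline M$ which is a complex space extending $M^{st}$.*

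Theorem C proves the surface case of the conjecture for the reduced structure. We make no claim about nilpotents on the stable moduli space. Near regular points that space is smooth, so this loses nothing in Theorem A.

All three results follow from the local model in Theorem 5, a holomorphic counterpart of Taubes–Donaldson gluing [DK, §8.2]. We remove small bidiscs around the bubbling points and transplant the bubbles to $\mathbb P^2$, where Donaldson's theorem [Do] describes them. Lemma 2 adapts to this pseudoconcave setting a rigidity principle used on compact Kähler manifolds in [BS]. Our quiver stability is modelled on King's [Ki]. The shrinking curves in §6.3 generalize those in Teleman's flip passages [Te].

We use three standard facts from [LT].

- A holomorphic section of a Hermite–Einstein bundle of degree $\le0$ is parallel, and is zero if the degree is negative.
- A set of line bundles with bounded $c_1$ and bounded degree is relatively compact in $\mathrm{Pic}(X)$.
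- The real linear map $\delta:H^1(X,\mathcal O)\to\mathbb R$, $\delta(\theta)=\deg(\mathcal O,\bar\partial+\theta)$, vanishes exactly when $b_1(X)$ is even. In that case the degree depends only on $c_1$.

## 2. Holomorphic structures outside small holes

Let $\Sigma\subset X$ be finite and non-empty. Choose disjoint coordinate balls $\{|z|<5\}$ centred at the points $x\in\Sigma$, and put
$$\Delta_x=\{|z_1|\le1,\ |z_2|\le1\},\qquad D_x=\{|z|<2\},\qquad \Omega=X\setminus\textstyle\bigcup_x\Delta_x .$$
We call the $\Delta_x$ *holes*. Let $\chi$ be a cut-off function equal to $1$ on $|z|\le3$ and supported in $|z|<4$. For a holomorphic bundle $F$ on $X$, define Hilbert spaces
$$\mathcal A^0(F)=\{u\in L^2_4(\Omega,F):\bar\partial u\in L^2_4\},\quad \mathcal A^1(F)=L^2_4(\Omega,\Lambda^{0,1}F),\quad \mathcal A^2(F)=L^2_3(\Omega,\Lambda^{0,2}F).$$
Since $\Omega$ is Lipschitz, $L^2_4(\Omega)$ is an algebra contained in $C^1(\bar\Omega)$. Elements of $\mathcal A^0$ are locally $L^2_5$ in $\Omega$.

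The units of the Banach algebra $\mathcal A^0(\mathrm{End}F)$ act holomorphically on $\mathcal A^1(\mathrm{End}F)$ by $g\cdot a=gag^{-1}-\bar\partial g\,g^{-1}$. If $a$ is *integrable*, that is $\bar\partial a+a\wedge a=0$, then $(F,\bar\partial+a)$ is a holomorphic bundle on $\Omega$. It has local $L^2_5$ frames depending holomorphically on holomorphic parameters (Koszul–Malgrange).

A bundle on $X$ *fills* $a$ if over $\Omega$ it is isomorphic to $(F,\bar\partial+a)$, with the isomorphism and its inverse of class $\mathcal A^0$. Fillings are unique by Hartogs' theorem.

**Lemma 1.** *The operator $\bar\partial:\mathcal A^0(F)\to\mathcal A^1(F)$ has closed range and kernel $H^0(X,F)$. The operator $\bar\partial:\mathcal A^1(F)\to\mathcal A^2(F)$ is onto.*

*Proof.* Hartogs' theorem gives the kernel. Trivialize $F$ on the charts. The complement of a hole in $\mathbb C^2$ is covered by the lines $z_1=c$ and $z_2=c$ with $|c|>1$. On such a line, a function $v$ supported in $|z|<4$ satisfies $\|v\|_{L^2}\le C\|\bar\partial v\|_{L^2}$. Applying this to the coordinate derivatives of $\chi u$ gives
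$$\|u\|_{L^2_4(\Omega)}\le C\big(\|\bar\partial u\|_{L^2_4(\Omega)}+\|u\|_{L^2_4(\Omega')}\big)$$
for some $\Omega'\Subset\Omega$. The restriction $\mathcal A^0\to L^2_4(\Omega')$ is compact, so the range is closed.

For surjectivity, extend a given $(0,2)$-form to $X$. Add a smooth form supported inside a hole so that the sum pairs to zero with $H^0(K_X\otimes F^*)$. This is possible by the identity theorem. The sum is exact on $X$ by Serre duality. ∎

Let $E,E'$ be polystable of the same slope, and define the Sobolev products with their Hermite–Einstein connections. Let $S(E,E')\subset\mathcal A^1(\mathrm{Hom}(E,E'))$ be the orthogonal complement of the exact forms, and put $S(E)=S(E,E)$. Holomorphic maps between such bundles are parallel, and so are their adjoints. Hence composition with these maps preserves the slices $S$.

Let $\mathfrak m$ be the orthogonal complement of $H^0(\mathrm{End}E)$ in $\mathcal A^0(\mathrm{End}E)$. By Lemma 1 and the implicit function theorem, for each small $a$ there is a unique small $u(a)\in\mathfrak m$ with
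$$\sigma(a):=e^{u(a)}\cdot a\in S(E).$$
The maps $u$ and $\sigma$ are holomorphic. They commute with unitary automorphisms of $E$ and preserve trace-freeness.

**Lemma 2.** *If $s\in S(E)$ and $s'\in S(E')$ are small, every $g\in\mathcal A^0(\mathrm{Hom}(E,E'))$ intertwining $\bar\partial+s$ and $\bar\partial+s'$ lies in $H^0(X,\mathrm{Hom}(E,E'))$.*

*Proof.* Write $g=g_0+g_1$, with $g_0$ holomorphic and $g_1$ orthogonal to the holomorphic maps. Then
$$\bar\partial g_1=(g_0s-s'g_0)+(g_1s-s'g_1),$$
and the first bracket lies in $S(E,E')$. Projecting to the exact forms and using Lemma 1 gives $\|g_1\|\le C(\|s\|+\|s'\|)\|g_1\|$. So $g_1=0$. ∎

We will often use the following observation.

**(E)** Let $f$ be a holomorphic map on a ball about $0$ in a Hilbert space, equivariant under a compact group whose actions extend to its complexification. Then $f(gv)=gf(v)$ for $g$ in the complexification, whenever $v$ and $gv$ lie in the ball. Indeed, this holds for each homogeneous term of the Taylor series.

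### Framed bundles

Fix a point $o$ on the line at infinity $\ell_\infty\subset\mathbb P^2$, and a Hermitian space $W$ of dimension $r$. A *framed bundle* is a bundle on $\mathbb P^2$, trivial on $\ell_\infty$, whose fibre at $o$ is identified with $W$. Fillings by framed bundles are required to respect this identification.

We apply the constructions above to the trivial bundle $\underline W$ on $\hat\Omega=\mathbb P^2\setminus\Delta$, where $\Delta\subset\mathbb C^2$ is the closed unit bidisc. There we take $\mathfrak m=\{u:u(o)=0\}$, so that $\sigma$ preserves framings. By Lemma 2, two small elements of $S(\underline W)$ filled by the same framed bundle are equal.

### Weak convergence

Consider pairs consisting of a bundle and an effective $0$-cycle, with no stability assumption. We say $(E_\nu,Z_\nu)$ *converges weakly* to $(E,Z)$ if there are a finite set $\Sigma\supset\operatorname{supp}Z$ and locally $L^2_5$ isomorphisms $\phi_\nu:E\to E_\nu$, over open sets exhausting $X\setminus\Sigma$, such that:

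- $\phi_\nu^*\bar\partial\to\bar\partial$ locally in $L^2_4$;
- the $Z_\nu$ accumulate only on $\Sigma$;
- for a small ball $U$ about any $x\in\Sigma$ and large $\nu$,
$$c_2(E_\nu|_U,\phi_\nu)+|Z_\nu\cap U|=Z(x).\tag{1}$$

The Chern number in (1) is relative to the boundary frame obtained from a frame of $E|_U$. One may always enlarge $\Sigma$. By Chern–Weil theory, convergence in $\overline M$ implies weak convergence, with $\Sigma=\operatorname{supp}Z$ and with $\phi_\nu$ preserving determinants. For framed pairs we require $\Sigma\subset\mathbb C^2$ and $\phi_\nu(o)=1$.

**Lemma 3.**

*(a) A sequence in $\overline M$ which converges weakly to a point of $\overline M$ converges to it in $\overline M$.*

*(b) Let $E,E'$ be framed bundles, with holes chosen in $\mathbb C^2$. Suppose $g_\nu\in\mathcal A^0(\mathrm{Hom}(E,E'))$ intertwines $\bar\partial+a_\nu$ and $\bar\partial+a'_\nu$, where $a_\nu,a'_\nu\to0$ and $g_\nu(o)=1$. Then $g_\nu$ converges in $\mathcal A^0$ to a framed isomorphism, and such an isomorphism is unique. In particular, weak limits of framed pairs are unique.*

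*Proof.* (a) By compactness it suffices to show that two weak limits $(E,Z),(E',Z')\in\overline M$ agree. Choose holes about a common $\Sigma$. Then $E_\nu$ fills forms $a_\nu\to0$ on $E$ and $a'_\nu\to0$ on $E'$. By Lemma 2, $e^{u(a'_\nu)}\phi_\nu'^{-1}\phi_\nu e^{-u(a_\nu)}$ is the restriction of a global isomorphism $E\to E'$. So the two relative Chern numbers in (1) agree, and $Z=Z'$.

(b) A homomorphism $E\to E'$ vanishing at $o$ vanishes on $\ell_\infty$. It then vanishes on every nearby line, since both bundles are trivial there, and so it is zero. Lemma 1 therefore gives $\|g\|\le C(\|\bar\partial g\|+|g(o)|)$.

Since $\|\bar\partial g_\nu\|=o(\|g_\nu\|)$, the sequence is bounded, and then Cauchy. Its limit is holomorphic with constant nonzero determinant. Equality of the limit cycles follows from (1) as before. ∎

## 3. ADHM data

Let $\mathbb M(W,k)$ be the space of tuples $y=(B_1,B_2,I,J)$ with $B_i\in\mathrm{End}\,\mathbb C^k$, $I:W\to\mathbb C^k$ and $J:\mathbb C^k\to W$. Put
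$$Y=\{[B_1,B_2]+IJ=0\},\qquad \mathcal U(r,k)=Y/\!/GL(k).$$
Each $y\in Y$ defines a complex $\mathcal O(-1)^k\xrightarrow{\alpha_y}\mathcal O^{2k}\oplus\underline W\xrightarrow{\beta_y}\mathcal O(1)^k$ on $\mathbb P^2$. On $\mathbb C^2$ it is given by
$$\alpha_y=(B_1-z_1,\ B_2-z_2,\ J)^t,\qquad\beta_y=(z_2-B_2,\ B_1-z_1,\ I).$$
Call $y$ *nondegenerate* if $\operatorname{im}I$ generates $\mathbb C^k$ under $B_1,B_2$ and $\ker J$ contains no nonzero invariant subspace. We use these known facts [Do, Na].

- Nondegenerate data modulo $GL(k)$ form the fine moduli space of framed bundles with $c_2=k$. The bundle is the cohomology of the complex.
- The orbit of $y$ is closed exactly when $y$ is the direct sum of a nondegenerate datum and *points*, meaning one-dimensional data $(b_1,b_2,0,0)$. Thus $\mathcal U(r,k)$ parametrizes framed pairs $(\hat E_y,Z_y)$ with $c_2(\hat E_y)+|Z_y|=k$.
- $\mathcal U(r,k)$ is normal [CB], and the nondegenerate locus is dense for $r\ge2$.

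It follows that a holomorphic family of framed bundles and cycles defines a holomorphic map to $\mathcal U(r,k)$.

We also use the Kempf–Ness theorem for a representation of a reductive group. The vectors of minimal norm in their orbits form a closed cone and have closed orbits. Every orbit closure contains one. Modulo the maximal compact subgroup, they form a space homeomorphic to the affine quotient.

Let $y$ have closed orbit. By [OSS, Lemma II.4.2.3], $c$ is an eigenvalue of $B_i$ exactly when the line $z_i=c$ meets $Z_y$ or $\hat E_y$ is nontrivial on it. On the remaining lines $z_1=c$ and $z_2=c$, the frames extending the framing on $\ell_\infty$ are, respectively,
$$w\mapsto(0,-(B_1-z_1)^{-1}Iw,\ w),\qquad w\mapsto((B_2-z_2)^{-1}Iw,\ 0,\ w).$$
Modulo $\operatorname{im}\alpha_y$, they differ at the point $z$ by
$$T_y(z)=1-J(B_1-z_1)^{-1}(B_2-z_2)^{-1}I.\tag{2}$$
The Laurent coefficients of $1-T_y$ are the matrices $JB_1^aB_2^bI$. Since $B_2B_1=B_1B_2+IJ$, for every word $w$ the matrix $Jw(B_1,B_2)I$ is a noncommutative polynomial without constant term in these coefficients.

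**Lemma 4.** *Convergence in $\mathcal U(r,k)$ is equivalent to weak convergence of framed pairs.*

*Proof.* Suppose $[y_\nu]\to[y]$, and choose minimal vectors $y_\nu\to y$. Away from $Z_y$, orthogonal projection between the spaces $\ker\beta\cap\ker\alpha^*$ gives isomorphisms $\phi_\nu$ under which the holomorphic structures converge smoothly. They are the identity on $\ell_\infty$.

To check (1), let $e$ be a frame of the cohomology on $\partial U$. The Chern number of the middle term over $U$, relative to the boundary frame $(\alpha,\beta^*,e)$, equals $c_2(\hat E|_U,e)+|Z\cap U|$. Indeed, the nondegenerate summand gives the first term, and each point in $U$ contributes the Euler number $1$ of its section $\alpha$. This integer is unchanged under small perturbations, which proves (1).

Conversely, assume weak convergence, and choose the $y_\nu$ minimal. For large $c_0$, the lines $z_i=c$ with $c_0\le|c|\le\infty$ form a compact family which misses $\Sigma$ and on which $\hat E_y$ is trivial. For large $\nu$ they miss $Z_{y_\nu}$, the bundle $\hat E_{y_\nu}$ is trivial on them, and its normalized frames converge uniformly. Hence the spectra of the $B_{i,\nu}$ are bounded. By (2), each sequence $J_\nu w(B_\nu)I_\nu$ is also bounded.

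If $|y_\nu|\to\infty$ along a subsequence, a limit of $y_\nu/|y_\nu|$ is a nonzero minimal vector with nilpotent $B_i$ and all $Jw(B)I=0$. Its nondegenerate summand is zero and its points are at the origin. So it is zero, a contradiction. Thus $y_\nu$ is bounded. Every limit point represents $[y]$, by the first part and Lemma 3(b). ∎

## 4. The local model

Fix $p=(E_0,Z_0)\in\overline M$, and let $\mu$ be the slope of $E_0$. Write $E_0=\bigoplus V_i\otimes E_i$, with the $E_i$ stable, pairwise non-isomorphic and of rank $r_i$. Choose a finite non-empty set $\Sigma\supset\operatorname{supp}Z_0$. For $x\in\Sigma$ put $k_x=Z_0(x)$, and let $W_x$ be the fibre of $E_0$ at $x$. Set
$$G=\mathrm{Aut}E_0=\prod GL(V_i),\qquad \Gamma=G\times\prod GL(k_x),$$
$$H=H^1(X,\mathrm{End}_0E_0),\qquad R=H\oplus\bigoplus_x\mathbb M(W_x,k_x).$$
Let $q:R\to R/\!/\Gamma$ be the quotient map. Let $R_\varepsilon$ be the open $\varepsilon$-ball for a Hermitian norm invariant under the unitary subgroup of $\Gamma$.

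An element $\rho=(h,y)\in R$ is a representation of a quiver. The *bundle vertices* $i$ carry $V_i$, and the *point vertices* $x$ carry $\mathbb C^{k_x}$. There are $h^1(\mathrm{Hom}(E_i,E_j))$ arrows $i\to j$, two loops at each $x$, and $r_i$ arrows in each direction between $i$ and $x$.

A subrepresentation has a *bundle part* $F=\bigoplus V_i'\otimes E_i$, which is a parallel subbundle of $E_0$. We define its *degree* by
$$d=\delta(\operatorname{tr}h|_F).$$
A representation is *stable* if it has degree $0$ and every proper nonzero subrepresentation has negative degree. It is *polystable* if it is a direct sum of stable ones.

A *holomorphic family of pairs* over a reduced space $T$ means a holomorphic bundle on $T\times X$ together with a holomorphic map from $T$ to a symmetric power of $X$.

**Theorem 5.** *For small $\varepsilon$ there is an equivariant holomorphic map $\kappa:R_\varepsilon\to H^2(\mathrm{End}_0E_0)$ with $\kappa(0)=0$ and the following properties. Put*
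$$\mathcal Z=\{(h,y)\in R_\varepsilon:\ y_x\in Y\text{ for all }x,\ \kappa(h,y)=0\},$$
*and let $\mathcal Z^{ps}$ be its set of polystable points.*

*(i) There is a continuous open map $\mathcal Z^{ps}\to\overline M$, $\rho\mapsto(E_\rho,Z_\rho)$, sending $0$ to $p$. Its fibres are the intersections of $\mathcal Z^{ps}$ with the $\Gamma$-orbits. Write $N$ for its image, and $\Phi:N\to R/\!/\Gamma$ for the continuous map induced by $q$.*

*(ii) The stable summands of $\rho$ correspond to the stable summands of $E_\rho$ and the points of $Z_\rho$. In particular, $(E_\rho,Z_\rho)\in M^{st}$ if and only if $\rho$ is stable.*

*(iii) $\Phi$ is holomorphic along holomorphic families of pairs in $N$. Conversely, let $\rho_t\in\mathcal Z^{ps}$ depend holomorphically on $t$, and suppose a fixed decomposition of each $\mathbb C^{k_x}$ splits $y_x$ into a nondegenerate datum and a sum of points. Then $(E_{\rho_t},Z_{\rho_t})$ is a holomorphic family.*

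### Step 0. Computing degrees away from the holes

There is a form $\omega'=\omega+\partial\gamma+\overline{\partial\gamma}\ge0$ which vanishes near $\Sigma$ and is positive outside small balls about $\Sigma$.

To construct it, write $\omega=i\partial\bar\partial|z|^2+\partial\gamma_0+\overline{\partial\gamma_0}$ near $x$, in coordinates in which $\omega(x)$ is standard. After subtracting its affine part, $\gamma_0=O(|z|^2)$. Cutting $\gamma_0$ off to zero on a small scale preserves positivity and makes the form Euclidean near $x$. Then replace $|z|^2$ by $\varphi(|z|^2)$, where $\varphi$ is convex, constant near $0$, and the identity outside a small interval.

The forms $\omega$ and $\omega'$ define the same degrees. Choose the charts of §2 inside $\{\omega'=0\}$. Trivializing each $E_i$ there identifies $E_0$ with $\underline W_x$, equivariantly under $G$.

For a scalar $(0,1)$-form $\theta$ on $\Omega$, put $\tau(\theta)=\frac i\pi\int\partial\theta\wedge\omega'$. This vanishes on exact forms. If $L,L'$ are line bundles on $X$ and $L'|_\Omega\cong(L,\bar\partial+\theta)$, comparing Chern forms on $\operatorname{supp}\omega'$ gives
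$$\deg L'=\deg L+\operatorname{Re}\tau(\theta).\tag{3}$$
In particular $\delta=\operatorname{Re}\tau$ on $H^1(X,\mathcal O)$.

### Step 1. Transfer to $\mathbb P^2$

Let $D=\{|z|<2\}\subset\mathbb P^2$. There is a bounded right inverse $\mathsf R$ of $\bar\partial$, from $L^2_4$ forms of type $(0,2)$ vanishing on $D$ to $L^2_4$ forms of type $(0,1)$ vanishing on $D$.

To define $\mathsf Rf$, first solve $\bar\partial b_0=f$ on $\mathbb P^2$ with $b_0\in L^2_5$, using $H^2(\mathbb P^2,\mathcal O)=0$. On the ball $D$, Kohn's solution operator [CS, Ch. 5] gives $b_0=\bar\partial v$ with $v\in L^2_5(D)$. Extend $v$ to $\tilde v\in L^2_5(\mathbb P^2)$ by a bounded linear operator, and put $\mathsf Rf=b_0-\bar\partial\tilde v$.

For small $a\in\mathcal A^1(\mathrm{End}_0E_0)$, regard $\chi a$ in the chart at $x$ as a form on $\hat\Omega$. The implicit function theorem gives a unique small $b$, vanishing on $D$, with
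$$b=-\mathsf R\big(\bar\partial\chi\wedge a+(\chi a+b)\wedge(\chi a+b)-\chi\,a\wedge a\big).$$
The argument of $\mathsf R$ vanishes on $D\setminus\Delta$ and is extended by zero over $\Delta$.

The trace-free form $e_x(a)=\chi a+b$ equals $a$ on $D\setminus\Delta$, and it depends holomorphically and equivariantly on $a$. It satisfies
$$\bar\partial e_x+e_x\wedge e_x=\chi(\bar\partial a+a\wedge a),$$
so it is integrable when $a$ is. Put $\Theta_x=\sigma\circ e_x$.

### Step 2. The transfer is Fredholm

Let $\mathcal S\subset S(E_0)$ and $\mathcal S_x\subset S(\underline W_x)$ be the sets of small integrable trace-free elements. By Lemma 1 they are Hilbert manifolds. Their tangent spaces at $0$ are the first cohomology groups of the complexes $\mathcal A^\bullet$ with trace-free coefficients, which we write $H^1(\Omega)$ and $H^1(\hat\Omega)_x$.

Let $\Lambda$ be the derivative at $0$ of $\Theta=(\Theta_x):\mathcal S\to\prod\mathcal S_x$. We claim there is an exact sequence
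$$0\to H\to H^1(\Omega)\xrightarrow{\ \Lambda\ }\bigoplus_xH^1(\hat\Omega)_x\to H^2(X,\mathrm{End}_0E_0)\to0.\tag{4}$$

Consider restriction from the Dolbeault complex $L^2_5\to L^2_4\to L^2_3$ on $X$ to $\mathcal A^\bullet$. It is the identity on the common subcomplex of forms vanishing near the holes. Its relative cohomology is therefore a sum of groups $H^j_x$, each depending only on a neighbourhood of $\Delta_x$.

The same groups occur on $\mathbb P^2$. There the long exact sequence, Hartogs' theorem and $H^1(\mathbb P^2,\mathcal O)=H^2(\mathbb P^2,\mathcal O)=0$ give $H^1_x=0$ and $H^2_x=H^1(\hat\Omega)_x$. The long exact sequence on $X$ is now (4). Its connecting map is $\Lambda$, because the derivative of $e_x$ sends a closed form to a closed form agreeing with it near the hole. Thus $\Lambda$ is Fredholm.

### Step 3. Construction of $\mathcal Z$ and $E_\rho$

For small $y\in\mathbb M(W_x,k_x)$, the bundle $\ker\beta_y\cap\ker\alpha_0^*$ is a graph over $\underline W_x$ on the closure of $\hat\Omega$. Apply $\bar\partial$ to its sections and project back along $\operatorname{im}\alpha_y\oplus\operatorname{im}\beta_0^*$. This defines an operator $\bar\partial+a(y)$ on $\underline W_x$. Let $\Psi_x(y)$ be the image under $\sigma$ of the trace-free part of $a(y)$. The map $\Psi_x$ is holomorphic, $U(k_x)$-invariant and $U(W_x)$-equivariant.

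For $y\in Y$, the operator $\bar\partial+a(y)$ is that of the cohomology of the ADHM complex, in a trivialization respecting the framing. The determinant of this cohomology is trivial, so removing the trace is a scalar gauge transformation equal to $1$ at $o$. Hence $\Psi_x(y)\in\mathcal S_x$, and $\hat E_y$ fills it if $y$ has closed orbit.

Choose a bounded equivariant projection $\pi$ from the trace-free part of $S(E_0)$ onto $H=\ker\Lambda$. If $b_1(X)$ is odd, we require
$$\tau(\operatorname{tr}(g\,\pi s))=\tau(\operatorname{tr}(gs))\qquad\text{for all }g\in H^0(\mathrm{End}E_0).\tag{5}$$
This is possible. The equivariant map $s\mapsto\tau(\operatorname{tr}(\,\cdot\,s))\in H^0(\mathrm{End}_0E_0)^*$ is already surjective on $H^0(\mathrm{End}_0E_0)\otimes H^1(\mathcal O)\subset H$. So $H$ has an invariant closed complement inside its kernel.

Identify each $\mathcal S_x$ locally with its tangent space by orthogonal projection, and project $\Psi_x$ in the same way. By (4) and the inverse function theorem, each small $\rho=(h,y)$ determines a unique small $s(\rho)\in\mathcal S$ with
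$$\pi s(\rho)=h,\qquad \kappa(\rho):=\Theta(s(\rho))-\Psi(y)\in(\operatorname{im}\Lambda)^\perp\cong H^2(\mathrm{End}_0E_0).$$
The maps $s$ and $\kappa$ are holomorphic, and (E) applies to them. Thus $\mathcal Z$ parametrizes all small solutions $(s,y)$ of
$$s\in\mathcal S,\qquad y_x\in Y,\qquad\Theta_x(s)=\Psi_x(y_x).\tag{6}$$

Let $\mathcal Z^\circ\subset\mathcal Z$ be the set where each $y_x$ has closed $GL(k_x)$-orbit. For $\rho\in\mathcal Z^\circ$, the bundle $\hat E_{y_x}$ fills $e_x(s)$, which equals $s$ on $D\setminus\Delta$. Glue the bundles $\hat E_{y_x}|_D$ to $(E_0|_\Omega,\bar\partial+s)$. This gives a bundle $E_\rho$ on $X$ filling $s$. Put $Z_\rho=\sum Z_{y_x}$; it lies in the interior of the holes.

Since $s$ is trace-free, $\det E_\rho\cong\mathcal D$. By excision, $c_2(E_\rho)=c_2(E_0)+\sum c_2(\hat E_{y_x})$. Hence $c_2(E_\rho)+|Z_\rho|=n$.

### Step 4. Isomorphism classes

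If $\rho,\rho'\in\mathcal Z^\circ$ lie in one $\Gamma$-orbit, then $s'\in Gs$ by (E), and the two pairs are isomorphic.

Conversely, suppose the pairs are isomorphic. Lemma 2 gives $s'=gs$ with $g\in G$. Hence $h'=gh$, and $\Psi_x(y'_x)=g\Psi_x(y_x)$ by (E) and (6). So $\hat E_{y'_x}$ is $\hat E_{y_x}$ with its framing changed by $g$. The cycles agree, so $y'_x\in GL(k_x)\,gy_x$. Thus $\rho'\in\Gamma\rho$.

### Step 5. Stability

**Claim 1.** *For small $\rho\in\mathcal Z^\circ$, every saturated subsheaf of $E_\rho$ of slope at least $\mu$ restricts on $\Omega$ to a parallel subbundle of $E_0$.*

Take $\rho_\nu\to0$ and such subsheaves $F_\nu$, of a fixed rank $m$. It suffices to prove the conclusion along a subsequence. Let $L_\nu=\det F_\nu$, with its nonzero map $\psi_\nu:L_\nu\to\bigwedge^mE_{\rho_\nu}$.

Give $E_{\rho_\nu}$ a $C^2$ metric equal to that of $E_0$ on a fixed neighbourhood of $\operatorname{supp}\omega'$. Its curvature is uniformly bounded there. The closed current $\xi_\nu=\frac i{2\pi}\partial\bar\partial\log|\psi_\nu|^2$, computed in holomorphic frames of $L_\nu$, represents $-c_1(L_\nu)$. On that neighbourhood $\xi_\nu\ge-C\omega$. Hence
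$$0\le\int(\xi_\nu+C\omega)\wedge\omega'=C'-\deg L_\nu\le C'-m\mu .$$
So $\deg L_\nu$ is bounded, and so is the mass of $\xi_\nu$ on compact subsets of $\{\omega'>0\}$. Every class in $H^2(X,\mathbb R)$ has a representative supported in this set, so $c_1(L_\nu)$ is bounded. After passing to a subsequence, $L_\nu=(L,\bar\partial+\theta_\nu)$ with $\theta_\nu\to0$ smoothly and $\deg L\ge m\mu$.

Normalize $\psi_\nu$ to have norm $1$ in $\mathcal A^0(L^{-1}\otimes\bigwedge^mE_0)$. Then $\bar\partial\psi_\nu\to0$. By Lemma 1 a subsequence converges to a nonzero holomorphic section. This section is parallel and pointwise decomposable, so it defines a parallel subbundle $F\subset E_0$.

Taking ratios of Plücker coordinates shows that $F_\nu|_\Omega$ is the image of $j_\nu=1+\gamma_\nu$, where $\gamma_\nu\to0$ in $\mathcal A^0(\mathrm{Hom}(F,F^\perp))$. The map $j_\nu$ intertwines $\bar\partial+b_\nu$ and $\bar\partial+s(\rho_\nu)$, where $b_\nu=\mathrm{pr}_F\,s(\rho_\nu)j_\nu\to0$. By Lemma 2, $j_\nu e^{-u(b_\nu)}$ is parallel for large $\nu$. This proves Claim 1.

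**Claim 2.** *Let $\rho\in\mathcal Z^\circ$. A parallel subbundle $F\subset E_0$ is preserved by $s=s(\rho)$ if and only if it is the bundle part of a subrepresentation. It then extends to a saturated subsheaf $F_\rho\subset E_\rho$ with $\deg F_\rho-\mu\operatorname{rk}F=d$.*

Given a subrepresentation, let $\lambda(t)\in\Gamma$ act by $t$ on it and by $1$ on its orthogonal complement. For $|t|\le1$ the vector $\lambda(t)\rho$ stays in the ball, and it converges as $t\to0$. By (E), $\lambda(t)s$ converges too, so $s$ preserves $F$.

Conversely, suppose $s$ preserves $F$. The same argument shows that $h=\pi s$ preserves $F$, and that $\Psi_x(y_x)=\Theta_x(s)$ preserves the constant subbundle with fibre $F_x\subset W_x$. By smallness, this subbundle is holomorphically trivial on the lines $z_i=c$ with $2\le|c|\le\infty$. So $T_{y_x}$ preserves $F_x$, and hence so does every $Jw(B)I$. Let $U_x(F)$ be the span of all the spaces $w(B)I(F_x)$. Then $F$ and the $U_x(F)$ form a subrepresentation.

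Levi's extension theorem, applied to the map to the Grassmannian, extends $F$ across the holes. If $b_1$ is odd, the degree formula follows from (3) and (5). If $b_1$ is even, both sides vanish, since $c_1(F_\rho)=c_1(F)$. This proves Claim 2.

We now deduce that **$\rho\in\mathcal Z$ is polystable if and only if $\rho\in\mathcal Z^\circ$ and $E_\rho$ is polystable.**

A stable representation with zero bundle part is a point, since its $B_i$ commute. A stable representation with nonzero bundle part has nondegenerate ADHM data, since subrepresentations with zero or full bundle part have degree $0$. So a polystable $\rho$ lies in $\mathcal Z^\circ$. Its decomposition splits $E_\rho$, by Claim 2 and Hartogs' theorem. The summands are stable of slope $\mu$ by Claims 1 and 2.

Conversely, let $\rho\in\mathcal Z^\circ$ with $E_\rho$ polystable. By Claim 1 its stable summands give an $s$-invariant parallel splitting $E_0=\bigoplus F_j$. The spaces $U_x(F_j)$ span the nondegenerate summand of $y_x$. Their sum is direct: if $\sum u_j=0$, then each $Jw(B)u_j\in(F_j)_x$ vanishes, so $u_j=0$ by nondegeneracy. Thus $\rho$ is the direct sum of points and of the representations $(F_j,U_x(F_j))$. The latter are stable by Claim 2 and nondegeneracy. This also proves (ii).

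### Step 6. Topology and holomorphy

*Openness.* Let $\rho\in\mathcal Z^{ps}$, and let $(E_\nu,Z_\nu)\to(E_\rho,Z_\rho)$ in $\overline M$. Then $E_\nu$ fills trace-free forms $a_\nu\to s=s(\rho)$. Hence $s_\nu=\sigma(a_\nu)\to s$ and $u(a_\nu)\to0$.

Glue $E_\nu|_{D_x}$ to $(\underline W_x,\bar\partial+e_x(s_\nu))$ to get a framed bundle $\hat E_\nu$. We have the given identifications with $\hat E_{y_x}$ on $D$, away from $Z_\rho$, and the identity of $\underline W_x$ on $\hat\Omega$. On the overlap they differ by $e^{u(a_\nu)}\to1$, so cutting off $u(a_\nu)$ patches them. Thus $(\hat E_\nu,Z_\nu\cap D_x)$ converges weakly to $(\hat E_{y_x},Z_{y_x})$.

By Lemma 4 and Kempf–Ness, these pairs are represented by data $y_{x,\nu}\to y_x$ with closed orbits. The same framed bundle fills $\Theta_x(s_\nu)$ and $\Psi_x(y_{x,\nu})$, so (6) holds. Therefore $\rho_\nu=(\pi s_\nu,y_\nu)$ converges to $\rho$ and represents $(E_\nu,Z_\nu)$. It is polystable by Step 5. This proves openness.

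*Continuity.* Let $\rho_\nu\to\rho$ in $\mathcal Z^{ps}$. Lemma 4 gives identifications $\hat E_{y_x}\to\hat E_{y_{x,\nu}}$ away from $Z_\rho$. On $\hat\Omega$, view these bundles as fillings of $e_x(s)$ and $e_x(s_\nu)$. By Lemma 3(b), the identifications then tend to the identity of $\underline W_x$. So they can be patched with the identity of $E_0|_\Omega$, which gives weak convergence on $X$. Lemma 3(a) and Step 4 complete the proof of (i).

*Holomorphy.* A holomorphic family of bundles is given locally by operators depending holomorphically on the parameter $t$. Apply the construction in the openness argument to it. Then $h_t$ and the framed pairs are holomorphic in $t$. Since $q$ factors through $H\times\prod\mathcal U(r,k_x)$, the map $\Phi$ is holomorphic along the family. Conversely, under the hypothesis in (iii), the cycles and all gluing data of Step 3 are holomorphic in $t$. This proves Theorem 5. ∎

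## 5. Proof of Theorem C

Suppose that $b_1(X)$ is even or that $E_0$ is stable. In the second case every $E_\rho$ is stable by Theorem 5(ii), which gives the openness assertion. In both cases every subrepresentation has degree $0$. So polystable means semisimple, which is equivalent to having closed orbit [LP].

By Kempf–Ness, $q(R_\varepsilon)$ is open and $\Gamma R_\varepsilon=q^{-1}q(R_\varepsilon)$. By (E), $\Gamma\mathcal Z$ is a closed invariant analytic subset of $\Gamma R_\varepsilon$. Its image $C=q(\mathcal Z)$ is therefore analytic in $q(R_\varepsilon)$ [Sn]. We give $C$ its reduced structure. By Theorem 5(i) and Kempf–Ness, $\Phi:N\to C$ is a homeomorphism.

The quotient $R/\!/\Gamma$ has a finite algebraic stratification by stabilizer type [Lu, LP]. Over each stratum there are local holomorphic sections through any given closed-orbit point, consisting of closed-orbit points with constant stabilizer. The isotypic decomposition is constant along such a section. So by Theorem 5(iii), $\Phi^{-1}$ is given locally on each stratum of $C$ by a holomorphic family of pairs. In particular, $\Phi$ maps $N\cap M^{st}$ biholomorphically onto the Zariski open set $C^s$ of simple representations.

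Define a sheaf $\mathcal O$ without reference to charts. Its sections are the continuous functions which are holomorphic on $M^{st}$ and along every holomorphic family of pairs with smooth base. Let $\mathcal O^c_C$ be the sheaf of continuous functions holomorphic on the smooth locus of $C$. It is the structure sheaf of the weak normalization, so it is coherent. We claim that $\Phi$ identifies $\mathcal O$ with
$$\mathcal O'=\{f\in\mathcal O^c_C:\ f|_{C^s}\text{ is holomorphic}\}.$$

A section of $\mathcal O^c_C$ pulls back to a holomorphic function under every holomorphic map from a manifold. So $\mathcal O'\subset\mathcal O$ by Theorem 5(iii). Conversely, the families above show that a section of $\mathcal O$ is holomorphic on a dense Zariski open subset of the smooth locus of $C$. By Riemann's extension theorem it lies in $\mathcal O^c_C$. This proves the claim.

The quotient $\mathcal O'/\mathcal O_C$ consists of the sections of $\mathcal O^c_C/\mathcal O_C$ supported on the analytic set $C\setminus C^s$. Hence $\mathcal O'$ is a coherent $\mathcal O_C$-algebra. Its analytic spectrum lies between $C$ and the weak normalization, so it is homeomorphic to $C$.

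Thus $\mathcal O$ is the structure sheaf of a reduced complex space, in which $M^{st}$ is a Zariski open subspace. The closure of $M^{st}$ is a union of irreducible components. ∎

If $E_0$ is stable and $p$ is regular, then $\kappa=0$. The scalars in $\Gamma$ act trivially, so $C$ is a neighbourhood of $0$ in $H\times\prod\mathcal U(r,k_x)$. This space is normal, so $\mathcal O'=\mathcal O_C$. This gives the charts of type (a) in Theorem A.

## 6. Proof of Theorem A

Let $X$ be of class VII and $\mathcal D=\mathcal O$. Then $H^2(\mathcal O)=0$, $h^1(\mathcal O)=1$, and the intersection form is negative definite. Identify $H^1(\mathcal O)$ with $\mathbb C$ so that $\delta=\operatorname{Re}$.

### 6.1. Regularity

By Serre duality, $p$ is regular exactly when $H^0(K_X\otimes\mathrm{End}E)=0$. This holds if $\deg K_X<0$. It is also an open condition on $\overline M$, because the estimate $\|u\|\le C\|\bar\partial u\|$ given by Lemma 1 survives small perturbations of $\bar\partial$.

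For part 1 it remains to show that $H^0(K_X\otimes F)=0$ for every unitary flat bundle $F$. By Hartogs' theorem we may assume $X$ minimal. If $X$ is not an Inoue surface, some Gauduchon metric has $\deg K_X<0$ [BTT, Remark 1.5]. Since $F$ is Hermite–Einstein of degree $0$ for every metric, the vanishing follows.

Now let $X$ be an Inoue surface, a quotient of $\mathbb H\times\mathbb C$ with coordinates $(w,z)$ [In]. The group contains an element acting on $w$ by a dilation $w\mapsto\alpha w$ with $\alpha>1$. It also contains elements of Jacobian $1$ acting on $w$ by a dense group of real translations. The volume form $(\operatorname{Im}w)^{-m}|dw\wedge dz|^2$ is invariant, for $m=1$ or $m=2$.

Write a section of $K_X\otimes F$ as $f\,dw\wedge dz$, with $f$ vector-valued. Then $(\operatorname{Im}w)^m|f|^2$ is invariant, hence bounded. By Liouville's theorem $f$ depends only on $w$.

The components of $f$ span a finite-dimensional space invariant under a dense group of real translations, hence under $d/dw$. So they are exponential polynomials, and $f$ is bounded near $w=0$. But $|f(\alpha^{-j}w)|^2=\alpha^{jm}|f(w)|^2$ for all $j$. Hence $f=0$, which proves part 1.

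From now on $p=(E_0,Z_0)$ is regular. Then $\kappa=0$, and $H^2(\mathrm{Hom}(E_i,E_j))=0$ for all $i,j$.

### 6.2. Smoothness at points of type (b)

The quiver has one *central* vertex, of dimension $1$. It is either the point of $Z_0$, or the non-flat summand $E_*$, which has $c_2=1$ and torsion $c_1$. The other vertices are flat line bundles, with multiplicities $m_i=\dim V_i$.

By Riemann–Roch, each of these other vertices has one loop, one arrow from the centre, one arrow to the centre, and no further arrows. The centre has $2$ loops if it is a point, and $2r_*+1$ loops if it is a bundle of rank $r_*$. So $\rho$ consists of the central loop variables and of triples
$$\xi_i\in\mathrm{End}V_i,\qquad v_i\in V_i,\qquad w_i\in V_i^*.$$

By [LP] and the Cayley–Hamilton theorem, the invariants of such a triple are generated by the $2m_i$ coefficients of
$$P_i(t)=\det(t-\xi_i),\qquad Q_i(t)=P_i(t)\,w_i(t-\xi_i)^{-1}v_i .$$
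Companion matrices show that these coefficients take arbitrary values. Trace-freeness imposes one linear equation. If the centre is a point, the ADHM equation $\sum w_iv_i=0$ imposes a second. In both cases the quotient is a linear space of dimension $2r$, and $q(\mathcal Z)$ is open in it.

We claim that each fibre of this quotient contains exactly one polystable orbit. The argument is a version of Kalman's realization theory.

A stable representation not containing the centre is one-dimensional, with purely imaginary loop value. Now consider a representation of degree $0$ containing the centre. Its subrepresentations without the centre are given by $\xi_i$-invariant subspaces of $\ker w_i$. Those with the centre are given by invariant subspaces containing $v_i$. So it is stable exactly when, on every generalized eigenspace of every $\xi_i$, with eigenvalue $\lambda$:

- the component of $v_i$ is cyclic if $\operatorname{Re}\lambda\le0$;
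- the component of $w_i$ is cyclic for the transpose if $\operatorname{Re}\lambda\ge0$.

Giving $P_i$ and $Q_i$ is equivalent to giving the dimension $m$ of each generalized eigenspace and the numbers $a_j=w(\xi-\lambda)^jv$ on it, for $0\le j<m$. These numbers are the coefficients of the principal part of $Q_i/P_i$ at $\lambda$. There are three cases.

- If $\operatorname{Re}\lambda<0$, the eigenspace must be $\mathbb C[t]/(t-\lambda)^m$ with $v=1$. Any values $a_j$ then determine a unique $w$.
- If $\operatorname{Re}\lambda>0$, the dual statement holds.
- If $\operatorname{Re}\lambda=0$, the part belonging to the central summand must be cyclic for both $v$ and $w$. Its dimension $m'$ is then the order of the pole of $Q_i/P_i$, and it exists and is unique as in the first case. The rest consists of $m-m'$ one-dimensional summands.

This proves the claim.

Every orbit over $q(R_\varepsilon)$ meets $R_\varepsilon$. So $\Phi:N\to q(\mathcal Z)\subset\mathbb C^{2r}$ is a continuous bijection. Applying this to smaller balls shows that $\Phi$ maps a compact neighbourhood of $p$ onto a neighbourhood of $0$. Hence $\Phi$ is a homeomorphism near $p$. On $M^{st}$ it is holomorphic by Theorem 5(iii), hence biholomorphic onto its image. This is the required smooth chart.

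Where all pairs $P_i,Q_i$ are coprime, the polystable representation is stable. This locus is non-empty, since $r\ge2$. So in the charts of both types (a) and (b), the space is normal and the complement of $M^{st}$ lies in a nowhere dense analytic set. By Riemann's extension theorem, the holomorphic functions in every chart are the continuous functions holomorphic on $M^{st}$. The charts are therefore compatible.

### 6.3. Non-extension at all other regular points

Suppose $p$ is of neither type (a) nor type (b). We show that every neighbourhood of $p$ contains the image of a nonconstant holomorphic map $\mathbb C^*\to M^{st}$. A complex space embeds locally in a bounded domain, so Liouville's theorem then rules out an extension at $p$.

This property is closed in $p$. Twist the stable summands of $E_0$ by distinct flat line bundles near $\mathcal O$, keeping the determinant trivial, and move the points of $Z_0$ apart. The resulting points converge to $p$, are regular, and are again of neither type. So we may assume that every vertex has dimension $1$, discarding any point vertex with $k_x=0$. There are at least two bundle vertices.

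**Lemma 6.** *There is a set $\mathsf A$ of arrows with no oriented cycle such that:*

- *its underlying graph connects all the vertices and is not a tree;*
- *each point vertex has an incoming and an outgoing arrow in $\mathsf A$.*

*Proof.* Put $c_i=c_1(E_i)\in H^2(X,\mathbb R)$ and $n_i=-\mathrm{ch}_2(E_i)$. The connection on $E_i$ is anti-self-dual. So $n_i\ge0$, with equality exactly when $E_i$ is flat. For $i\ne j$ let $e_{ij}$ be the number of arrows $i\to j$. Riemann–Roch gives
$$e_{ij}+e_{ji}=-2\,\mathrm{ch}_2(\mathrm{Hom}(E_i,E_j))=2(r_jn_i+r_in_j+c_i\cdot c_j).\tag{7}$$

This vanishes only if $\mathrm{Hom}(E_i,E_j)$ is flat, that is, if both curvatures equal the same scalar $2$-form. If the graph on the bundle vertices is disconnected, all the curvatures therefore equal one scalar form. That form is zero, because the determinant is flat. So this graph is connected unless $E_0$ is flat.

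*Case $Z_0\ne0$.* Number the bundle vertices so that, if $E_0$ is not flat, there is an arrow $1\to2$. Take all arrows $1\to x$, $x\to j$ and $1\to j$, for $j\ge2$ and all point vertices $x$. They form a tree only if $|Z_0|=1$, all $r_i=1$ and $E_0$ is flat. That is type (b), which we excluded.

*Case $Z_0=0$.* Now $E_0$ is not flat, so the graph is connected. It suffices to find $i\ne j$ with $e_{ij}\ge2$. We can then take a spanning tree through one of these arrows and add a parallel arrow.

Suppose some $c_i\ne0$. Since $c_i^2<0$ and $\sum c_j=0$, we have $c_i\cdot c_j\ge1$ for some $j\ne i$. Also $n_i>0$, so (7) exceeds $2$, as required.

Otherwise all $c_i=0$. Then the $n_i$ are integers and $e_{ij}=r_jn_i+r_in_j$. Say $n_1\ge1$, which forces $r_1\ge2$. If all $e_{1j}\le1$, then $n_1=1$, and $r_j=1$, $n_j=0$ for $j\ge2$. This is again type (b). ∎

Give the arrows of $\mathsf A$ positive weights so that inflow equals outflow at each point vertex. This is possible because no arrow of $\mathsf A$ joins two point vertices. Let $d_i$ be the outflow minus the inflow at the bundle vertex $i$, so that $\sum d_i=0$.

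For $\eta>0$ and $\lambda\in\mathbb C^*$, define $\rho(\eta,\lambda)\in R$ as follows.

- One arrow of $\mathsf A$, lying on a cycle of the underlying graph, has value $\lambda$.
- The other arrows of $\mathsf A$ have value $1$.
- The component in $H^1(\mathrm{End}E_i)$ is $(\eta d_i/r_i)\,\mathrm{id}\in H^1(\mathcal O)\cdot\mathrm{id}$.
- All other components are zero.

The ADHM equations hold, because $\mathsf A$ has no oriented cycle. A proper nonzero subrepresentation is a set of vertices which no arrow of $\mathsf A$ leaves. Its degree is $-\eta$ times the total weight entering it, which is negative by connectedness. So $\rho(\eta,\lambda)$ is stable.

Since $\mathsf A$ has no oriented cycle, the torus $\Gamma$ can make all its arrows arbitrarily small, uniformly for $\lambda$ in a compact set. The orbit of $\rho(\eta,\lambda)$ therefore contains points of norm $O(\eta)$, with a constant independent of $\lambda$.

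For small $\eta$, Theorem 5 now gives a holomorphic map $\mathbb C^*\to M^{st}$ with image in any prescribed neighbourhood of $p$. The arrows of value $1$ connect all the vertices, so distinct values of $\lambda$ give distinct orbits. Hence the map is injective.

This proves part 2. Regularity and extendability are open conditions, so part 3 follows from §5 and §6.2. ∎

### 6.4. Proof of Corollary B

Everything except the statement on Hopf surfaces is immediate from Theorem A. A primary Hopf surface has $\pi_1=\mathbb Z$, $b_2=0$ and a nonzero effective anticanonical divisor. So $\deg K_X<0$, and every point of $\overline M$ is regular.

For $n=1$, at most one stable summand of $E$ is non-flat, and the flat ones are line bundles. Thus every point is of type (b) or lies in $M^{st}$, which is smooth of dimension $2r$. ∎
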